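# Infinitely many extremal domains in every closed Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed Riemannian manifold of dimension $n\ge2$. We prove that for every $\lambda>0$ there are infinitely many pairwise non-homeomorphic smooth domains in $M$ that are extremal for the first Dirichlet eigenvalue and have first eigenvalue $\lambda$. We prove the same with the volume prescribed instead, for every volume in $[(1-\delta_n)|M|,|M|)$, where $\delta_n>0$ depends only on $n$. No symmetry, curvature or genericity assumption is made. This answers two questions of Delay and Sicbaldi. It also gives homogeneous solutions of the one-phase Bernoulli problem of infinitely many topological types in every dimension at least three.

## 1. Introduction

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\geq 2$, and $|\cdot|$ denotes volume. A connected open set $\Omega\subset M$ with smooth nonempty boundary is *extremal* if it is a critical point of the first Dirichlet eigenvalue $\lambda_1$ under volume-preserving deformations. By Garabedian–Schiffer [GS] and El Soufi–Ilias [EI], this holds exactly when there is a solution of

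$$
\Delta u+\lambda u=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad |\nabla u|=1\ \text{ on }\partial\Omega. \tag{1}
$$

In that case $\lambda=\lambda_1(\Omega)$.

Extremal domains are the spectral counterpart of constant mean curvature hypersurfaces. The basic question is how many of them a general manifold contains. For minimal hypersurfaces the corresponding question is Yau's conjecture, whose proof was completed by Song [So].

### Previous results

* **Small volume.** Pacard and Sicbaldi [PS] perturbed small geodesic balls centred near a nondegenerate critical point of the scalar curvature. Delay and Sicbaldi [DS] removed the nondegeneracy assumption.
* **Large volume.** Sicbaldi [Si] perturbed the complement of one small ball, assuming that $n\ge4$ and that the scalar curvature has a nondegenerate critical point. Delay and Sicbaldi [DS, §1] asked for such domains in every closed manifold. They also asked for doubly periodic perforated domains in $\mathbb R^2$ on which (1) is solvable.
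* **Minimizers.** Lamboley and Sicbaldi [LS] proved that $\lambda_1$ has a minimizer of each volume. It is smooth below the critical dimension of the one-phase problem, which is seven according to the recent preprint [O].
* **Round spheres.** Hines, Kolesar and McGrath [HKM] used discrete symmetry and Kapouleas's linearized doubling method to solve (1) on $S^n$ with $\lambda=n$, for $n=2,3$. They obtain any large number of holes in $S^2$, and any large square number in $S^3$. Firester, Tsiamis and Zhao [FTZ] constructed extremal domains in $S^n$ from isoparametric foliations. These have one or two boundary components.

To my knowledge, infinitely many extremal domains with one given eigenvalue, or one given volume, were known only in manifolds with special symmetry.

### Results

Say that $\Omega$ *has $N$ holes* if it is the complement of $N$ disjoint smoothly embedded closed balls. Domains with different numbers of holes are not homeomorphic.

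**Theorem A (prescribed eigenvalue).** *There is $c_n>0$ depending only on $n$, and for each $M$ there are $N_M\in\mathbb N$ and $c_M>0$, such that $M$ contains an extremal domain with $N$ holes and $\lambda_1(\Omega)=\lambda$ whenever*

* *$N\ge N_M$ and $0<\lambda\le c_n(N/|M|)^{2/n}$, or*
* *$N\ge1$ and $0<\lambda\le c_M(N/|M|)^{2/n}$.*

*In particular, for every $\lambda>0$ such a domain exists for all sufficiently large $N$. For fixed $\lambda$, the holes of these domains become equidistributed as $N\to\infty$.*

**Theorem B (prescribed volume).** *There is $\delta_n>0$ depending only on $n$, and for each $M$ there is $\delta_M>0$, such that $M$ contains an extremal domain with $N$ holes and volume exactly $(1-\delta)|M|$ whenever*

* *$N\ge N_M$ and $0<\delta\le\delta_n$, or*
* *$N\ge1$ and $0<\delta\le\delta_M$.*

*In particular, every volume in $[(1-\delta_n)|M|,|M|)$ is the volume of infinitely many pairwise non-homeomorphic extremal domains.*

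The holes are strictly convex perturbations of geodesic balls of nearly equal radii. So the case $N=1$ of Theorem B answers the first question of [DS]. I do not prove infinite multiplicity at volumes below $(1-\delta_n)|M|$.

Applying Theorem A to a flat torus and lifting answers the second question.

**Corollary C.** *For every lattice in $\mathbb R^n$, $n\ge2$, and every $\lambda>0$, problem (1) has a lattice-periodic solution on the complement of a periodic family of disjoint smooth convex bodies. For small $\lambda$ one can take one body per period cell.*

Next take $M=S^n$ and $\lambda=n$. Extend $u$ by zero, and then to $\mathbb R^{n+1}$ as a function homogeneous of degree one.

**Corollary D.** *For every $k\ge3$ and all sufficiently large $N$, the one-phase problem*
$$\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\{u>0\}\setminus\{0\}$$
*has a one-homogeneous solution $u\ge0$ in $\mathbb R^k$ whose free boundary is the cone over $N$ disjoint smooth spheres.*

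This was known for $k=3$, and for $k=4$ with $N$ a large square [HKM]. For $k\ge5$, the previously known examples with smooth link have at most two boundary components; see [FTZ].

### Method

All estimates must be uniform in $N$, and in Theorem B the holes do not become small relative to their spacing as $N\to\infty$. We do not start from an approximate solution. Instead we replace each hole by an exact local energy (§3) and solve a max–min problem.

For fixed centres we minimize over nearly constant positive functions $u$ (§4). The form $\int|\nabla u|^2-\lambda u^2$ may have arbitrarily large index, but the total energy is strictly convex in $u^2$. We then maximize over the centres. Comparing with configurations in which one hole has been moved shows that no constraint is active (§§5–6). The max–min value is minus one half of the total volume of the holes, and this lets us prescribe the volume (§7).

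Several ingredients come from elsewhere.

* Convexity in $u^2$ is classical; see [BBL].
* The separation argument adapts an argument of Lieb for Coulomb gases; see [RS].
* Maximizing a reduced energy over many points is familiar from spike solutions; see [AWZ].
* Solving modulo translations and removing the obstruction variationally follows [PS, PX, DS].
* Chu and Stern [CS] relate a Coulomb-type energy to minimal surface doublings.

The proofs use only standard elliptic theory and the free boundary regularity theorem of Kinderlehrer and Nirenberg [KN].

## 2. Scales

Constants $C,c>0$ and implied constants depend only on $n$. The construction has one small parameter $q>0$. The symbol $o(1)$ denotes a quantity that tends to zero with $q$, uniformly in $M$, $N$ and all other data.

An integer $K=K(n)\ge10$ will be fixed in §3. Put

$$
\varepsilon=q^{1/(2n)},\qquad \eta=q/\varepsilon,\qquad \kappa=q^{K/2},\qquad L=\log(1/q),\qquad
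\gamma=\begin{cases}q,&n=2,\\ 1,&n\ge3.\end{cases}
$$

Then $\eta\le\varepsilon^3$, $\eta^2\le\varepsilon q$ and $\varepsilon L=o(1)$.

### Rescaling the manifold

Choose $\iota>0$ so that normal coordinates exist on every ball of radius $4\iota$ in $M$ and satisfy there
$$|\partial^\beta(g_{ij}-\delta_{ij})|\le \iota^{-|\beta|}/(10n)\qquad(|\beta|\le10).$$
Choose $P>0$ so that $\int_M\zeta^2\le P\iota^2\int_M|\nabla\zeta|^2$ whenever $\int_M\zeta=0$. Given $N\geq1$, let $d=(|M|/N)^{1/n}$. Our standing assumption is

$$
q\le q_n,\qquad qd\le \iota e^{-P}, \tag{2}
$$

where $q_n>0$ is small and depends only on $n$.

From now on we replace $g$ by $(q^Kd)^{-2}g$. Then $|M|=Nq^{-Kn}$, and the length $\iota$ becomes

$$
R_*=\iota/(q^Kd)\ge e^Pq^{1-K}. \tag{3}
$$

In normal coordinates on any ball of radius $3/q$ we have $\|g-g_0\|_{C^{10}}\le\kappa/2$, where $g_0$ is the Euclidean metric. In the rescaled metric we shall solve (1) for every $\lambda$ with

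$$
(1-\varepsilon)q^{Kn+1}\le\lambda\le(1+\varepsilon)q^{Kn+1}. \tag{4}
$$

Thus $\lambda\le q\kappa$, and $\lambda|M|/N$ lies between $(1-\varepsilon)q$ and $(1+\varepsilon)q$.

### The round hole

Let $B\subset\mathbb R^n$ be the unit ball, $S=\partial B$ and $\omega=|S|$. For small $r>0$ put

$$
I=\int_r^1t^{1-n}dt,\qquad U=r^{n-1}I,\qquad Q=\frac\omega I,\qquad s=\frac rU .
$$

The radial harmonic function that vanishes with slope one on $\{|x|=r\}$ equals $U$ on $S$. The number $Q$ is the capacity of the hole in $B$. We have

$$
\frac{d\log Q}{d\log r}=s,\qquad \frac{d\log U}{d\log r}=n-1-s,\qquad s\to n-2\quad(r\to0). \tag{5}
$$

So $r$ and $Q$ are increasing functions of $U$ for small $U$. Define
$$F(U)=\tfrac12QU^2-\frac{\omega r^n}{2n}.$$
By (5), $F'(U)=QU$ and $UQ'(U)=Qs/(n-1-s)$.

Define $U_\pm$ by $Q(U_\pm)=(1\pm2\varepsilon)q$. Then $U_+/U_-\ge1+c\varepsilon>1+\eta$. On $[U_-,U_+]$,

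$$
r/U\asymp\gamma,\qquad q\asymp\gamma r^{n-2},\qquad UQ'(U)\asymp\gamma q. \tag{6}
$$

If $n=2$, we also have $\log(1/r)\asymp1/q$.

## 3. The energy of one hole

In this section $g$ is any smooth metric on $\overline B$ with $\|g-g_0\|_{C^{10}}<\kappa$, and $|\lambda|<\kappa$. Fix $\alpha\in(0,1)$. Let $mf=\omega^{-1}\int_Sf\,d\theta$ be the Euclidean mean on $S$, and write
$$J_A(u)=\tfrac12\int_A\big(|\nabla u|^2-\lambda u^2\big).$$
Let $\mathcal A$ be the set of $f\in H^{1/2}(S)$ with $U_-\le f\le U_+$ and $\sup f\le(1+\eta)\inf f$. Suprema and infima are essential ones.

We consider holes
$$D=\{t\theta:\ \theta\in S,\ 0\le t\le\rho(\theta)\},$$
where $\rho\in C^{2,\alpha}(S)$ is positive, small, and orthogonal to the spherical harmonics of degree one.

Given boundary data $f$, let $h$ solve $(\Delta+\lambda)h=0$ in $B$ with $h=f$ on $S$. Let $w$ solve the same equation in $B\setminus D$ with $w=f$ on $S$ and $w=0$ on $\partial D$. Extend $w$ by zero to $D$. The unit normal $\nu$ points out of $D$ on $\partial D$, and out of $B$ on $S$.

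**Proposition 1.** *If $K$ is large and $q$ is small, one can assign a hole $D=D(f)$ to each $f$ in an $L^2$-neighbourhood of $\mathcal A$ so that, for some $b\in\mathbb R^n$,*

$$
(|\nabla w|^2-1)\,\rho^{n-1}\sqrt{\det g}=b\cdot\theta\quad\text{at the point }\rho(\theta)\theta,\ \text{ for all }\theta\in S. \tag{7}
$$

*The assignment commutes with orthogonal changes of coordinates. The function $\rho$ and the energy*
$$W(f)=J_B(w)-J_B(h)-\tfrac12|D|$$
*are $C^2$ in $f$ for the $L^2$ norm, jointly with $\lambda$ and with the parameters of any smooth family of metrics. For fixed $q$, the first derivatives of $W$ in $\lambda$ and in these parameters are bounded on $\mathcal A$, locally uniformly in the parameters.*

*For $f\in\mathcal A$ and $U=mf$ we have $\|\rho/r(U)-1\|_{C^{2,\alpha}}\le q$, and*

$$
|W(f)-F(U)|\le\varepsilon q^2U^2, \tag{8}
$$
$$
|W'(f)\psi-F'(U)\,m\psi|\le\varepsilon^2\gamma qU\,m|\psi|, \tag{9}
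$$
$$
|W''(f)(\psi,\psi)-F''(U)(m\psi)^2|\le\varepsilon^2\gamma q\,m(\psi^2). \tag{10}
$$

**Proof.** Write $\mathsf T$ for a bound of the form $C\gamma^{-C}$, with $C$ independent of $K$. It may increase from line to line, finitely many times. If $n\ge3$, then $\mathsf T$ is a constant and $r\asymp q^{1/(n-2)}=o(1)\varepsilon^2$. If $n=2$, then $r$ is exponentially small in $1/q$. So we can fix $K$ large, and then $q_n$ small, such that

$$
\mathsf T(r+\kappa)\le\varepsilon^2\gamma,\qquad \mathsf T(r\eta+\kappa)\le\varepsilon q. \tag{11}
$$

*Step 1: the linear problem.* Fix a base value $U\in[U_-,U_+]$, or one slightly outside this interval. Put $r=r(U)$ and use the coordinate $y=x/r$.

On the annulus $\{1\le|y|\le1/r\}$, let $C^{j,\alpha}_\beta$ be the usual weighted Hölder space. Its norm is the supremum of $|y|^\beta$ times the scale-invariant $C^{j,\alpha}$ norm at scale $|y|$. Take $\beta=1/2$ if $n\ge3$ and $\beta=0$ if $n=2$.

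On functions vanishing on the outer sphere, the Euclidean map $z\mapsto(\Delta z,z|_S)$ is an isomorphism
$$C^{2,\alpha}_\beta\longrightarrow C^{0,\alpha}_{\beta+2}\times C^{2,\alpha}(S)$$
whose inverse has norm at most $C\gamma^{-2}$. This follows from the maximum principle and scaled Schauder estimates. The barrier is $|y|^{-1/2}$ if $n\ge3$, and $1+\log^2(1/r)-\log^2|y|$ if $n=2$.

Let $g_r$ be the metric with coefficients $g_{ij}(ry)$. For small $a\in C^{2,\alpha}(S)$, let $D_a$ be the body with radial function $1+a$. For $k\in C^{10}(\{|y|\le3\})$, solve

$$
(\Delta_{g_r}+\lambda r^2)z=0\ \text{ outside }D_a,\qquad z=U/r+k\ \text{ on }\partial D_a,\qquad z=0\ \text{ on }\{|y|=1/r\}.
$$

Pull this problem back to the annulus by $y\mapsto(1+\chi(|y|)a(y/|y|))y$, where $\chi$ is a fixed cutoff equal to $1$ near $1$ and to $0$ on $[2,\infty)$. The resulting operator between the weighted spaces is a $C^4$ function of $(a,g,\lambda)$, with bounds independent of $r$. Here we use $r^2\le|y|^{-2}$.

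Put $\pi=(k,g-g_0,\lambda)\in C^{10}\times C^{10}\times\mathbb R$. For $\|a\|+\|\pi\|<1/\mathsf T$ the operator is invertible by a Neumann series. The pulled-back solution is then $C^4$ in $(a,\pi)$, with derivatives bounded by $\mathsf T$.

The same is therefore true of the following two maps, computed in the metric $g_r$:

$$
\mathcal N(a,\pi)=\Pi\Big[\big((\partial_\nu(k-z))^2-1\big)(1+a)^{n-1}\sqrt{\det g_r}\,\Big]\in C^{1,\alpha}(S),
$$
$$
\mathcal G(a,\pi)=\tfrac12\int_{\partial D_a}(U/r+k)\,\partial_\nu(k-z)-\tfrac12|D_a|.
$$

The bracket is evaluated at $(1+a(\theta))\theta$, and $\Pi$ removes the spherical harmonics of degree one.

*Step 2: the shape.* We have $\mathcal N(0,0)=0$. The radial solution $U/r-z$ has first derivative $1$ and second derivative $1-n$ on $S$. Hence
$$\partial_a\mathcal N(0,0)=2\Pi\big(\Lambda_r-(n-1)\big),$$
where $\Lambda_ra$ is minus the radial derivative on $S$ of the harmonic extension of $a$ that vanishes on the outer sphere.

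On constants $\Lambda_r$ has eigenvalue $s$. On harmonics of degree $j\ge1$ it has eigenvalue
$$\frac{n-2+j+jr^{2j+n-2}}{1-r^{2j+n-2}}=n-2+j+O(jr^{2j}).$$
So, as $r\to0$, the operator $\Lambda_r-(n-1):C^{2,\alpha}\to C^{1,\alpha}$ converges in norm to $\Lambda-1$. Here $\Lambda$ is the Dirichlet-to-Neumann map of the unit ball, with eigenvalues $j$. By Schauder theory for the Robin problem, $\Lambda-1$ is an isomorphism between the ranges of $\Pi$. Thus $\partial_a\mathcal N(0,0)$ has a uniformly bounded inverse there.

We apply the implicit function theorem. For $\|\pi\|<1/\mathsf T$, the equation $\mathcal N=0$ has a solution $a(\pi)=\Pi a(\pi)$, unique in a ball of radius $c\gamma^C$. The derivatives of order one to three of $a(\pi)$, and of
$$G(\pi)=\mathcal G(a(\pi),\pi),$$
are bounded by $\mathsf T$.

*Step 3: the estimates.* For boundary data $f$, take $k(y)=(h(ry)-U)/r$. Then $w(ry)/r=U/r+k-z$ near the hole. So $\mathcal N=0$ is exactly (7) for $\rho=r(1+a)$. Since $h-w\in H^1_0(B)$, integration by parts gives
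$$J_B(w)-J_B(h)=J_B(h-w)=\tfrac12\int_{\partial D}h\,\partial_\nu w .$$
Therefore $W(f)=r^nG(\pi)$. If $k$ is a small constant, $g=g_0$ and $\lambda=0$, then by uniqueness the hole is round. This gives

$$
r^nG(k,0,0)=F(U+rk)\qquad\text{for constant }k. \tag{12}
$$

Let $h_\psi$ be the solution in $B$ with boundary values $\psi$. Its Poisson kernel at the origin is $(1+O(\kappa))/\omega$. Together with interior estimates, this gives

$$
\|h_\psi(r\,\cdot)-m\psi\|_{C^{10}(|y|\le3)}\le C(r+\kappa)\,m|\psi|,\qquad \|h_1(r\,\cdot)-1\|_{C^{10}(|y|\le3)}\le C\kappa. \tag{13}
$$

Now let $f\in\mathcal A$, and take $U=mf$ as the base value. Writing $f=U+(f-U)$, we get $\|\pi\|\le\mathsf T(r\eta+\kappa)$ from (13). By (11), Step 2 applies, $\|a\|\le q$, and $a$ lies well inside the ball of uniqueness.

Condition (7) does not involve the base value. So uniqueness shows that nearby base values give the same hole, and that the construction commutes with orthogonal maps. We may therefore keep the base value fixed when differentiating in $f$. The function $k$ is affine in $f$, bounded for the $L^2$ norm, and smooth in the parameters. This proves the regularity statements.

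Finally compare $G$ and its first two $k$-derivatives at $\pi$ with their values at $0$. By (12) and (13), the left sides of (8), (9) and (10) are at most
$$\mathsf Tr^n(r\eta+\kappa),\qquad \mathsf Tr^{n-1}(r+\kappa)\,m|\psi|,\qquad \mathsf Tr^{n-2}(r+\kappa)\,m(\psi^2),$$
respectively. Now use (6) and (11). ∎

By Hadamard's formula, the derivative of $J_B(w)-\frac12|D|$ in a direction $\dot\rho$, with $f$ fixed, is
$$\tfrac12\int_S(|\nabla w|^2-1)\rho^{n-1}\sqrt{\det g}\ \dot\rho\,d\theta.$$
By (7) this vanishes for every allowed $\dot\rho$. So *first derivatives of $W$ can be computed with $D$ held fixed*. In particular,

$$
W'(f)\psi=\int_S\psi\,\partial_\nu(w-h)\,dA. \tag{14}
$$

## 4. Minimizing with the centres fixed

For $x\in M$, identify the unit geodesic ball $B_x$ with $B$ by normal coordinates. Let $m_xu$ and $W_x(u)$ be $m$ and $W$ applied to the trace of $u$ on $\partial B_x$. They do not depend on the frame. We also regard $m_x$ as a probability measure on $\partial B_x$. Define

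$$
\mathcal X=\{(x_1,\dots,x_N)\in M^N:\ \operatorname{dist}(x_i,x_j)\ge4\text{ for }i\ne j\},
$$
$$
\mathcal K=\{u\in H^1(M):\ U_-\le u\le U_+,\ \ \sup u\le(1+\eta)\inf u\}.
$$

The set $\mathcal X$ is compact. It is nonempty because $|M|=Nq^{-Kn}$ exceeds the volume of $N$ balls of radius $4$. For $X\in\mathcal X$ write $m_i=m_{x_i}$, and set

$$
E_X(u)=J_M(u)+\sum_{i=1}^NW_{x_i}(u),\qquad e(X)=\min_{\mathcal K}E_X .
$$

The set $\mathcal K$ is weakly closed in $H^1$. By compactness of the trace, $W_{x_k}(u_k)\to W_x(u)$ whenever $x_k\to x$ and $u_k\rightharpoonup u$ in $\mathcal K$. So the minimum is attained and $e$ is continuous.

**Lemma 2 (convexity in $u^2$).** *For $u,v\in\mathcal K$ and $\varphi=v/u$,*

$$
E_X(v)-E_X(u)\ge\tfrac12E_X'(u)[u(\varphi^2-1)]+(\tfrac12-Cq)\int_Mu^2|\nabla\varphi|^2+c\gamma q\sum_im_i\big((v-u)^2\big). \tag{15}
$$

*If $u$ is a minimizer, the first term on the right is nonnegative. In particular the minimizer is unique.*

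**Proof.** The path $u_t=((1-t)u^2+tv^2)^{1/2}$, $0\le t\le1$, lies in $\mathcal K$. Its initial velocity is $u(\varphi^2-1)/2$, which gives the sign assertion. Write $\dot u_t=u_t\psi$. Then $\ddot u_t=-u_t\psi^2$, and
$$\frac{d^2}{dt^2}J_M(u_t)=\int_Mu_t^2|\nabla\psi|^2.$$

Fix $i$, and put $m=m_i$ and $U=mu_t$. By the Poincaré trace inequality,
$$T:=m(u_t)\,m(u_t\psi^2)-(m(u_t\psi))^2=U\min_{c'\in\mathbb R}m\big(u_t(\psi-c')^2\big)\le C\int_{B_{x_i}}u_t^2|\nabla\psi|^2 .$$
Also $(m(u_t\psi))^2\ge\frac12m(\dot u_t^2)-T$. Using $F'=QU$, $F''=Q+UQ'$, and then (9), (10) and (6), we obtain

$$
\begin{aligned}
\frac{d^2}{dt^2}W_{x_i}(u_t)&\ge UQ'(U)\,(m(u_t\psi))^2-QT-C\varepsilon^2\gamma q\,m(\dot u_t^2)\\
&\ge c\gamma q\,m(\dot u_t^2)-Cq\int_{B_{x_i}}u_t^2|\nabla\psi|^2 .
\end{aligned}
$$

Sum over the disjoint balls $B_{x_i}$ and apply Taylor's formula with integral remainder. For the boundary terms use
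$$|\dot u_t|=\frac{|v^2-u^2|}{2u_t}\ge\frac{|v-u|}2.$$
For the gradient term, Taylor's formula for the Dirichlet integral alone gives
$$\int_0^1(1-t)\int_Mu_t^2|\nabla\psi|^2\,dt=\tfrac12\int_M\Big(|\nabla v|^2-\nabla u\cdot\nabla\frac{v^2}u\Big)=\tfrac12\int_Mu^2|\nabla\varphi|^2 .$$
This proves (15). ∎

From now on $u$ is the minimizer of $E_X$, with $\underline u=\inf u$ and $\overline u=\sup u$. By (9), $\sigma_i=W_{x_i}'(u)$ is a positive measure on $\partial B_{x_i}$. For any $U\in[\underline u,\overline u]$ it satisfies, in the sense of densities,

$$
\sigma_i=(1+O(\varepsilon^2))\,Q(U)U\,m_i=(1+O(\varepsilon))\,q\underline u\,m_i. \tag{16}
$$

Put $\sigma=\sum_i\sigma_i$.

**Lemma 3.** *We have $U_-<\underline u\le\overline u<U_+$, and*

$$
E_X'(u)=-\Delta u-\lambda u+\sigma=\mu^--\mu^+, \tag{17}
$$

*where*
$$0\le\mu^+\le\lambda u\,\mathbf 1_{\{u=\overline u\}}\,\mathrm{vol},\qquad 0\le\mu^-\le\mathbf 1_{\{u=\underline u\}}\,\sigma,\qquad \int u\,d\mu^+=\int u\,d\mu^-.$$
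*If $\overline u<(1+\eta)\underline u$, then $\mu^\pm=0$.*

**Proof.** Suppose $\overline u=U_+$. Then $\underline u>U_-$, so $(1-t)u\in\mathcal K$ for small $t>0$. But (4) and (16) give
$$E_X'(u)[u]\ge NqU_+^2\big[(1+2\varepsilon)(1-C\varepsilon^2)-(1+\varepsilon)\big]>0,$$
contradicting minimality.

Suppose $\underline u=U_-$. Then $u+t\in\mathcal K$ for small $t>0$. But
$$E_X'(u)[1]\le NqU_-\big[(1-2\varepsilon)(1+C\varepsilon^2)-(1-\varepsilon)\big]<0,$$
again a contradiction. Hence $tu\in\mathcal K$ for all $t$ near $1$, and $E_X'(u)[u]=0$.

If $\overline u<(1+\eta)\underline u$, every smooth variation is allowed, so $E_X'(u)=0$.

Otherwise we use the Lewy–Stampacchia argument. Let $\zeta\ge0$ be smooth and $\tau>0$. Put $\chi=\min\{(\overline u-u)/\tau,1\}$. Then $u+t\zeta\chi\in\mathcal K$ for small $t>0$, so $E_X'(u)[\zeta\chi]\ge0$. Discard the term $\int\zeta\nabla u\cdot\nabla\chi\le0$ and let $\tau\to0$. Since $\nabla u=0$ almost everywhere on level sets, we get
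$$E_X'(u)\ge-\lambda u\mathbf 1_{\{u=\overline u\}}.$$
The same argument with $u-t\zeta\min\{(u-\underline u)/\tau,1\}$ gives
$$E_X'(u)\le\mathbf 1_{\{u=\underline u\}}\sigma.$$
So $E_X'(u)$ is a measure of the stated form. The balance of $\mu^+$ and $\mu^-$ is the identity $E'_X(u)[u]=0$. ∎

The next estimate holds however unevenly the centres are distributed.

**Lemma 4 (coercivity).** *Let $v\in\mathcal K$, $\varphi=v/u$ and $\mathcal D=E_X(v)-E_X(u)$. Then*
$$\mathcal D\ge(\tfrac12-Cq)\,\underline u^2\int_M|\nabla\varphi|^2,\qquad \mathcal D\ge c\gamma\lambda\,\underline u^2\int_M(\varphi-1)^2 .$$

**Proof.** Each of the three terms on the right of (15) lies between $0$ and $\mathcal D$. This gives the first inequality.

Put $f=\varphi-1$ and test (17) with $f^2/u$. Since $\nabla u\cdot\nabla(f^2/u)\le|\nabla f|^2$, we get

$$
\lambda\underline u^2\int_M f^2\le\underline u^2\int_M|\nabla f|^2+\int f^2u\,d\sigma+\int f^2u\,d\mu^+. \tag{18}
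$$

By (15) and (16), the first two terms on the right are at most $C\mathcal D/\gamma$.

Suppose $\mu^+\ne0$. For $\mu^+$-almost every $x$ and $\mu^-$-almost every $y$ we have $u(x)=(1+\eta)u(y)$ and $v(x)\le(1+\eta)v(y)$. Hence $0<\varphi(x)\le\varphi(y)$, and
$$f(x)^2\le2f(y)^2+2\big(\varphi(y)^2-\varphi(x)^2\big).$$
Integrate against $(u\mu^+)\otimes(u\mu^-)$ and divide by the common mass of the two factors. This gives
$$\int f^2u\,d\mu^+\le2\int f^2u\,d\mu^-+2E_X'(u)[u(\varphi^2-1)]\le C\mathcal D/\gamma,$$
because $\mu^-\le\sigma$. Insert this in (18). ∎

## 5. Potential estimates

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $1\le R\le R_*$ define

$$
\Psi_x^R(z)=\int_{\max\{\operatorname{dist}(x,z),1\}}^\infty\frac{\chi(t/R)}{\omega t^{n-1}}\,dt,\qquad \Psi_x=\Psi_x^{1/q}.
$$

Both $\Psi^R_x$ and $\|\nabla\Psi_x^R\|_2^2$ are at most $C\log(2R)$. A computation in polar coordinates gives, as measures,

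$$
\Delta\Psi_x=-m_x+O(\kappa)(m_x+\mathrm{vol})\quad\text{on }B(x,1/q). \tag{19}
$$

**Lemma 5.** *Let $\zeta\in H^1(M)$, $x,y\in M$ and $c_0\in\mathbb R$. Then*

$$
|m_x\zeta-m_y\zeta|^2\le CL\int_M\big(|\nabla\zeta|^2+\gamma\lambda(\zeta-c_0)^2\big). \tag{20}
$$

*If $\operatorname{dist}(x,y)\le L^2$, then also*

$$
|m_x\zeta-m_y\zeta|^2\le\big(2(m_x\Psi_x-m_y\Psi_x)+o(1)\big)\int_M|\nabla\zeta|^2. \tag{21}
$$

**Proof.** Let $\vartheta_x$ be the volume density in normal coordinates at $x$, and let $t=\operatorname{dist}(x,\cdot)$. Integration by parts in $t$ gives

$$
m_x\zeta=\int\frac{\nabla\Psi_x^R\cdot\nabla\zeta}{\vartheta_x}+\int k_x\zeta,\qquad k_x=-\frac{\chi'(t/R)}{R\,\omega t^{n-1}\vartheta_x}. \tag{22}
$$

Here $k_x$ is a probability density, bounded by $CR^{-n}$ and supported in $B(x,2R)$. So for every constant $c_1$,
$$|m_x\zeta-c_1|^2\le C\log(2R)\int_M|\nabla\zeta|^2+CR^{-n}\int_M(\zeta-c_1)^2,$$
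and the same holds at $y$.

Put $R_0=(\gamma\lambda)^{-1/n}$, so that $\log R_0\le CL$. If $R_0\le R_*$, take $R=R_0$ and $c_1=c_0$. Otherwise take $R=R_*$ and let $c_1$ be the mean of $\zeta$. The last term is then at most $CPR_*^{2-n}\int|\nabla\zeta|^2$, and $P\le\log R_*\le CL$ by (3). This proves (20).

For (21), take $R=1/q$ and $Z=\Psi_x-\Psi_y$. Now the densities $\vartheta_x,\vartheta_y$ in (22) are $1+O(\kappa)$. The function $k_x-k_y$ has integral zero, is supported in $B(x,3R)$, and is bounded by $CqL^2R^{-n}$. By (22) and the Poincaré inequality on that ball,

$$
\Big|m_x\zeta-m_y\zeta-\int\nabla Z\cdot\nabla\zeta\Big|\le CqL^2\|\nabla\zeta\|_2. \tag{23}
$$

Apply this with $\zeta=\Psi_x$. Since $\|\nabla\Psi_y\|_2^2-\|\nabla\Psi_x\|_2^2=O(\kappa L)$, we obtain
$$\|\nabla Z\|_2^2=2\int\nabla Z\cdot\nabla\Psi_x+\|\nabla\Psi_y\|_2^2-\|\nabla\Psi_x\|_2^2=2(m_x\Psi_x-m_y\Psi_x)+o(1).$$
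Now (21) follows from (23) and the Cauchy–Schwarz inequality. ∎

For $X\in\mathcal X$ put $\mathfrak m=\mathrm{vol}+\sum_jm_j$.

**Lemma 6.** *Let $f\in H^1(B(y,20))$ satisfy $|\Delta f|\le C\mathfrak m$. Then $f$ is continuous, and the following hold.*

*(a) If $f\ge0$, then $\sup_{B(y,10)}f\le C(f(y)+1)$.*

*(b) Suppose $\operatorname{dist}(y,x_j)\le6$ and $\Delta f\ge\frac12m_j-o(1)\mathfrak m$ on $B(y,10)$. Then $f(y)\le\sup_{B(y,10)}f-c$.*

*(c) Suppose $\Delta f\ge-o(1)\mathfrak m$ and $|f|\le CL$ on $B(y,1)$. Then $f(y)\le m_yf+o(1)$.*

**Proof.** At most $C$ of the spheres $\partial B_{x_j}$ meet $B(y,20)$. The singularity of the Green function is uniformly integrable over unit spheres. So on the balls of radius $1$, $10$ and $20$ about $y$, a measure bounded by $\mathfrak m$ has a continuous Green potential bounded by $C$.

Write $f$ as a harmonic function plus a Green potential. This gives continuity, and (a) follows from Harnack's inequality.

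For (b), use the ball of radius $10$. Its Green function with pole $y$ is at least $c$ on $\partial B_{x_j}$.

For (c), use the ball of radius $1$. Its harmonic measure at $y$ is $(1+O(\kappa))m_y$, and $\kappa L=o(1)$. ∎

## 6. Maximizing over the centres

Now let $X$ maximize $e$ on $\mathcal X$, and let $u$ be the minimizer of $E_X$. Put
$$p=\frac{u-\underline u}{q\underline u}.$$
Then $0\le p\le1/\varepsilon$. By Lemma 3 and (16), $|\Delta p|\le C\mathfrak m$. So $p$ is continuous and $\min p=0$.

**Lemma 7 (moving one hole).** *Let $x=x_i$. Suppose $y\in M$ satisfies $\operatorname{dist}(y,x_j)\ge4$ for all $j\ne i$. Then*

$$
m_yp-m_xp\le CL. \tag{24}
$$

*If also $\operatorname{dist}(x,y)\le L^2$, then*

$$
m_y(p+\Psi_x)\le m_x(p+\Psi_x)+o(1). \tag{25}
$$

**Proof.** Let $X'\in\mathcal X$ be obtained by replacing $x$ with $y$. Let $v$ minimize $E_{X'}$, and put $\underline v=\inf v$ and $\mathcal D=E_X(v)-E_X(u)$. Since $e(X')\le e(X)$,

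$$
\mathcal D+W_y(v)-W_x(v)\le0. \tag{26}
$$

By (8) and the mean value theorem for $F$, there is a number $\beta=1+O(\varepsilon)$ with
$$W_y(v)-W_x(v)=\beta q\underline v\,(m_yv-m_xv)+O(\varepsilon q^2\underline v^2).$$

Define $\zeta$ by $v/\underline v=(1+q\zeta)\,u/\underline u$. Both $|q\zeta|$ and $qp$ are at most $\eta$, and $\eta^2\le\varepsilon q$. So
$$v/\underline v=1+q(p+\zeta)+O(\varepsilon q).$$
With $\widehat{\mathcal D}=\mathcal D/(q\underline v)^2$, inequality (26) becomes

$$
\beta(m_yp-m_xp)\le\beta|m_x\zeta-m_y\zeta|-\widehat{\mathcal D}+C\varepsilon. \tag{27}
$$

Put $c_0=(\underline u/\underline v-1)/q$. Lemma 4 reads
$$\widehat{\mathcal D}\ge(\tfrac12-Cq)\int_M|\nabla\zeta|^2,\qquad \widehat{\mathcal D}\ge c\gamma\lambda\int_M(\zeta-c_0)^2 .$$
By Lemma 5, therefore,
$$|m_x\zeta-m_y\zeta|^2\le4H\widehat{\mathcal D},$$
where we may always take $H=CL$. If $\operatorname{dist}(x,y)\le L^2$, we may take $H=m_x\Psi_x-m_y\Psi_x+o(1)$.

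The right side of (27) is then at most $\beta^2H+C\varepsilon$. Since $H\le CL$ and $\varepsilon L=o(1)$, we get $m_yp-m_xp\le H+o(1)$. ∎

**Lemma 8 (the constraints on $u$ are inactive).** *We have $\max p\le CL$. Consequently $\mu^\pm=0$, and*

$$
\Delta u+\lambda u=\sigma\quad\text{on }M. \tag{28}
$$

**Proof.** Let $y$ be a maximum point of $p$ and $z$ a minimum point. By Lemma 6(a) there is $C_0=C_0(n)$ with
$$p\le C_0\ \text{ on }B(z,10),\qquad p\ge\max p-C_0\ \text{ on }B(y,10).$$
We may assume $\max p>C_0$. Then $\mu^+=0$ on $B(z,10)$ and $\mu^-=0$ on $B(y,10)$.

Some centre $x_i$ lies within distance $2$ of $z$. Otherwise (17) would give $\Delta u=-\lambda u<0$ near the minimum point $z$. Hence $m_ip\le C_0$.

On $B(y,10)$, equations (16) and (17) give $\Delta p\ge\frac12\sum_jm_j-C\lambda/q$, and $\lambda/q=o(1)$. Since $y$ is a maximum point, Lemma 6(b) shows that no centre lies within distance $6$ of $y$.

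So we may move $x_i$ to $y$. By (24), $\max p-2C_0\le CL$.

For small $q$ this gives $\max p<1/\varepsilon$, which means $\overline u<(1+\eta)\underline u$. Apply Lemma 3. ∎

**Lemma 9 (the constraints on $X$ are inactive).** *We have $\operatorname{dist}(x_i,x_j)>5$ for $i\ne j$.*

**Proof.** Fix $x=x_i$. On $B(x,L^2)$ consider
$$f=p+\Psi_x-\frac{\operatorname{dist}(x,\cdot)^2}{L}.$$
By (16), (19) and (28), the charge on $\partial B_x$ cancels up to $o(1)$:

$$
\Delta f\ge\tfrac12\sum_{j\ne i}m_j-o(1)\mathfrak m. \tag{29}
$$

We have $f(x)\ge0$, and $0\le p+\Psi_x\le CL$ by Lemma 8. So $f$ attains its maximum at a point $y$ with $\operatorname{dist}(x,y)\le CL$. In particular $B(y,20)\subset B(x,L^2)$, and $|f|\le CL$ on $B(y,1)$.

By (29) and Lemma 6(b), $\operatorname{dist}(y,x_j)>6$ for all $j\ne i$. So Lemma 7 applies to $y$. Using Lemma 6(c) and then (25),

$$
\max f\le m_yf+o(1)\le m_y(p+\Psi_x)+o(1)\le m_x(p+\Psi_x)+o(1)=m_xf+o(1). \tag{30}
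$$

Suppose $\operatorname{dist}(x,x_j)\le5$ for some $j\ne i$. Then every point of $\partial B_x$ is within distance $6$ of $x_j$. Lemma 6(b) gives $f\le\max f-c$ on $\partial B_x$, which contradicts (30). ∎

## 7. Proofs of the theorems

**Proposition 10.** *Assume (2) and (4). Let $X$ maximize $e$, let $u$ minimize $E_X$, and let $D_i\subset B_{x_i}$ be the hole assigned to the trace of $u$ by Proposition 1. Then $\Omega=M\setminus\bigcup_iD_i$ is a smooth extremal domain with $\lambda_1(\Omega)=\lambda$. Moreover,*

$$
|M\setminus\Omega|=-2\max_{X\in\mathcal X}\ \min_{v\in\mathcal K}E_X(v). \tag{31}
$$

**Proof.** *The eigenfunction.* Let $h_i,w_i$ be the functions of §3 in $B_{x_i}$. By (28), $u=h_i$ in $B_{x_i}$. Define $\hat u=w_i$ in $B_{x_i}$ and $\hat u=u$ elsewhere.

By (28) and (14), the jump of the normal derivative of $u$ across $\partial B_{x_i}$ is $\partial_\nu(w_i-h_i)$. So $\hat u$ has no jump, and $\Delta\hat u+\lambda\hat u=0$ in $\Omega$. The function $\hat u$ vanishes on $\partial\Omega$. It is positive in $\Omega$, by the maximum principle in each $B_{x_i}\setminus D_i$, which applies because $\lambda$ is small. Since $\Omega$ is connected, $\lambda=\lambda_1(\Omega)$.

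Also $J_M(\hat u)=0$. Hence
$$E_X(u)=J_M(\hat u)-\tfrac12\sum_i|D_i|=-\tfrac12|M\setminus\Omega|,$$
which is (31).

*The Neumann condition.* Fix $i$. We must show that the vector $b$ in (7) vanishes.

Move $x=x_i$ along a geodesic $x(t)$ with unit initial velocity $\mathbf e$, and keep the other centres fixed. By Lemma 9, the new configuration $X(t)$ lies in $\mathcal X$ for small $|t|$.

Let $\mathcal P_t$ be parallel transport along the geodesic. Choose a smooth family of diffeomorphisms $\Phi_t$ of $M$, with $\Phi_0=\mathrm{id}$, equal to $\exp_{x(t)}\circ\mathcal P_t\circ\exp_x^{-1}$ on $B_x$ and to the identity outside $B(x,2)$. Its initial velocity $\xi$ satisfies $\xi=\mathbf e+o(1)$ on $D_i$, in normal coordinates at $x$.

Composition with $\Phi_t$ preserves $\mathcal K$. The functional
$$E^t(v)=E_{X(t)}(v\circ\Phi_t^{-1})$$
is $E_X(v)$ computed with the metric $g_t=\Phi_t^*g$ and the original charts. By Proposition 1, $\partial_tE^t(v)$ is continuous in $(t,v)$ for the $H^1$ norm, and bounded on $H^1$-bounded subsets of $\mathcal K$.

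Let $v_t$ minimize $E^t$. Maximality of $X$ and minimality of $u$ give

$$
E^t(v_t)\le E^0(u)\le E^0(v_t). \tag{32}
$$

So $v_t$ is bounded in $H^1$, and $E^0(v_t)\to E^0(u)$ as $t\to0$. By uniqueness of the minimizer, $v_t\rightharpoonup u$. The Dirichlet integrals then converge, so $v_t\to u$ strongly. Apply the mean value theorem to $E^t(v_t)-E^0(v_t)\le0$, for both signs of $t$. We obtain
$$\partial_tE^t(u)\big|_{t=0}=0.$$

In computing this derivative we may hold $D_i$ fixed, by the remark before (14). We may also hold $w_i$ and $h_i$ fixed, because each minimizes $J$ for its boundary values. Since $h_i=u$ in $B_x$, Hadamard's formula gives

$$
0=\frac d{dt}\Big|_{t=0}\Big(J_M(\hat u\circ\Phi_t^{-1})-\tfrac12|\Phi_t(D_i)|\Big)=\tfrac12\int_{\partial D_i}(|\nabla\hat u|^2-1)\langle\xi,\nu\rangle\,dA .
$$

Let $\Theta(z)=|z|-\rho(z/|z|)$. On $\partial D_i=\{\Theta=0\}$ we have
$$\langle\xi,\nu\rangle\,dA=d\Theta(\xi)\,\rho^{n-1}\sqrt{\det g}\;d\theta,\qquad d\Theta(\xi)=\mathbf e\cdot\theta+o(1).$$
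By (7), therefore,
$$\int_S(b\cdot\theta)\,(\mathbf e\cdot\theta+o(1))\,d\theta=0.$$
If $b\neq0$, the choice $\mathbf e=b/|b|$ makes the left side $|b|(\omega/n+o(1))>0$. Hence $b=0$, and $\hat u$ solves (1).

*Smoothness.* The boundary is $C^{2,\alpha}$, and $\hat u$ is $C^{2,\alpha}$ up to it. The function $\hat u$ solves an elliptic equation with smooth coefficients, with $\hat u=0$ and $|\nabla\hat u|=1$ on the boundary. Under these conditions the theorem of Kinderlehrer and Nirenberg [KN] states that the boundary is $C^\infty$. ∎

The estimate on $\rho$ in Proposition 1 shows that the holes are strictly convex and nearly round. Their radii $r(m_iu)$ agree up to a factor $1+O(\eta)$.

We now return to the original metric. Choose $N_M$ so that $d\le\iota e^{-P}$ for $N\ge N_M$, and put
$$q_M=\min\{q_n,\ \iota e^{-P}|M|^{-1/n}\}.$$
Then (2) holds if $N\ge N_M$ and $q\le q_n$. It also holds if $N\ge1$ and $q\le q_M$.

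### Proof of Theorem A

The rescaled eigenvalue $q^{Kn+1}$ corresponds to the eigenvalue $q^{K(n-2)+1}d^{-2}$ in the original metric. Given the target $\lambda$, define $q$ by
$$q^{K(n-2)+1}=\lambda d^2.$$
Proposition 10 then gives the domain, with $c_n=q_n^{K(n-2)+1}$ and $c_M=q_M^{K(n-2)+1}$.

For equidistribution, let $\zeta\in C^\infty(M)$. In the rescaled metric, (28) gives
$$\int\zeta\,d\sigma=\lambda\int\zeta u+\int(u-\underline u)\Delta\zeta.$$
Divide by $\lambda\underline u|M|=Nq\underline u$ and use (16):
$$\frac1N\sum_im_i\zeta=\frac1{|M|}\int_M\zeta+O(\varepsilon)\|\zeta\|_\infty+O(\eta)\frac{\|\Delta\zeta\|_\infty}\lambda .$$
Every term is scale invariant. If $\lambda$ is fixed in the original metric and $N\to\infty$, then $q\to0$, and the original radii $q^Kd$ of the spheres tend to zero. So $N^{-1}\sum_i\zeta(x_i)$ converges to the mean of $\zeta$. ∎

### Proof of Theorem B

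Let $r_0(q)$ be the radius at which $Q=q$. The function
$$\delta(q)=q^{Kn}\,\omega\,r_0(q)^n/n$$
is continuous and increasing, and tends to $0$ with $q$. Put $\delta_n=\delta(q_n)$ and $\delta_M=\delta(q_M)$. Given $N$ and $\delta$ as in the theorem, choose $q$ with $\delta(q)=\delta$. Then (2) holds.

Keep $q$ and $N$ fixed, and work in the rescaled metric. Let $\lambda$ vary over the interval (4). The sets $\mathcal X$ and $\mathcal K$ do not change. By Proposition 1, $E_X(v)$ is Lipschitz in $\lambda$, uniformly on $\mathcal X\times\mathcal K$. By (31), the fraction
$$V(\lambda)=|M\setminus\Omega|/|M|$$
does not depend on the choice of maximizer, and it is continuous in $\lambda$.

Consider the endpoints $\lambda_\pm=(1\pm\varepsilon)q^{Kn+1}$. Integrating (28) gives $\sigma(M)=\lambda_\pm\int u$. By (16),
$$Q(m_iu)=(1\pm\varepsilon)(1+O(\varepsilon^2))\,q\qquad\text{for every }i.$$
Since $0<s\le n$ in (5), the radii $r_i=r(m_iu)$ satisfy $\pm(r_i/r_0-1)\ge c\varepsilon$.

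Proposition 1 gives $|D_i|=(1+O(q))\,\omega r_i^n/n$, and $|M|=Nq^{-Kn}$. Since $q/\varepsilon=o(1)$, it follows that
$$V(\lambda_-)<\delta<V(\lambda_+).$$
By the intermediate value theorem, $V(\lambda)=\delta$ for some $\lambda$ in the interval. The corresponding domain has $N$ holes and volume $(1-\delta)|M|$. ∎
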